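\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\BZ}{{\mathbf Z}}
\newcommand{\BP}{{\mathbf P}}
\newcommand{\BH}{{\mathbb H}}
\newcommand{\CO}{{\mathcal O}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Fr}{Fr}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{question}[subsection]{Question}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\begin{document}

\title{Subset sums of vectors and products of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite sequence of vectors over a field. We study two questions.

(1) When does some subset sum of $A$ avoid a prescribed value in every coordinate?

(2) When is every vector of $\BZ_p^n$ a subset sum of $A$?

Both lead to the monomials of a product of linear forms, for which we prove a best possible criterion of Hall type. In characteristic zero it shows that the smallest essential cover of $\{0,1\}^m$ has exactly $\lceil m/2\rceil+1$ hyperplanes, and it proves Kahn's permanent conjecture and the list version of the 1-2-3 conjecture. In characteristic $p$ it gives the permanent conjecture of Alon, Linial and Meshulam when $p$ is large in terms of the number of distinct vectors.
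\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field and let $A$ be a sequence of $m$ vectors in $K^n$, viewed as the columns of an $n\times m$ matrix. Its set of subset sums is
$$S_A=\{Ax : x\in\{0,1\}^m\}.$$
For $n=1$ and $K=\BZ_p$ with $p$ large, Nguyen, Szemer\'edi and Vu \cite{NSV} found exactly how many distinct elements force a nonempty zero sum, and described the largest sets with $S_A\ne\BZ_p$. For sequences of vectors, length alone says little, as most terms may lie in a small subspace. One therefore looks for conditions of Hall type in the following two questions.

\begin{question}\label{q1}
Given $c\in K^n$, when does $S_A$ contain a vector which differs from $c$ in every coordinate?
\end{question}

\begin{question}\label{q2}
For $K=\BZ_p$, when is $S_A=\BZ_p^n$?
\end{question}

The Combinatorial Nullstellensatz reduces both to finding a monomial with small exponents in a product of linear forms. The difficulty is that the coefficients of the forms are arbitrary, so the terms of the product can cancel. We determine how much room is needed to rule this out.

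We write $[n]=\{1,\dots,n\}$. Given linear forms $\ell_1,\dots,\ell_n$ in $x_1,\dots,x_m$ and a set $J\subset[n]$, let $V(J)$ be the set of $i$ such that $x_i$ has a nonzero coefficient in some $\ell_j$ with $j\in J$. Let $\rk(J)$ be the dimension of the span of these forms. A polynomial \emph{contains} a monomial if the coefficient of that monomial is nonzero.

\subsection{A sharp bound for covers of the cube}

The vector in Question \ref{q1} fails to exist exactly when the $n$ equations $(Ax)_j=c_j$ cover $\{0,1\}^m$. A cover by affine hyperplanes is \emph{essential} if none of the hyperplanes can be omitted and every variable occurs in one of them. Let $e(m)$ be the least size of an essential cover of $\{0,1\}^m\subset\mathbf R^m$. Linial and Radhakrishnan \cite{LR} introduced this quantity and proved

\begin{theorem}
$\Omega(m^{1/2})\le e(m)\le\lceil m/2\rceil+1$.
\end{theorem}

The lower bound was raised by Yehuda and Yehudayoff \cite{YY}, by Araujo, Balogh and Mattos \cite{ABM}, and by Sauermann and Xu \cite{SX}, who reached the order $(m/\log m)^{2/3}$. Our first result shows that the upper bound is the truth.

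\begin{theorem}\label{t:cover}
Let $K$ have characteristic zero and let $X_1,\dots,X_m\subset K$ be finite and nonempty. If $n$ hyperplanes form an essential cover of $X_1\times\dots\times X_m$, then
$$\sum_{i=1}^m(|X_i|-1)\le 2n-2.$$
In particular, $e(m)=\lceil m/2\rceil+1$ for every $m\ge1$.
\end{theorem}

For $m=2k$ the value is attained by the hyperplanes $x_{2i-1}=x_{2i}$, $i\in[k]$, together with $x_1+\dots+x_{2k}=k$. For $m=2k-1$, put $x_{2k}=0$ in these equations.

\subsection{Permanents and products of linear forms}

The algebraic form of Question \ref{q1} is a conjecture of Kahn (see \cite{Yu1}): if $M$ is an invertible $n\times n$ matrix, then the $n\times 2n$ matrix $(M\ M)$ has an $n\times n$ submatrix with nonzero permanent. Yu \cite{Yu1} proved that $M$ itself has a square submatrix of order at least $n/2$ with nonzero permanent.

Our main theorem shows that in characteristic zero only the positions of the nonzero entries are needed.

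\begin{theorem}\label{t:main}
Let $\ell_1,\dots,\ell_n$ be linear forms in $x_1,\dots,x_m$ over a field of characteristic zero. Let $b_1,\dots,b_n\ge1$ and $a_1,\dots,a_m\ge0$ be integers such that
\begin{equation}\label{e:hall}
\sum_{j\in J}(b_j+1)\le 1+\sum_{i\in V(J)}a_i\qquad\text{for all }J\subset[n].
\end{equation}
Then $\ell_1^{b_1}\cdots\ell_n^{b_n}$ contains a monomial $x_1^{\alpha_1}\cdots x_m^{\alpha_m}$ with $\alpha_i\le a_i$ for all $i$.
\end{theorem}

The coefficients of the square-free monomials in $\ell_1\cdots\ell_n$ are the $n\times n$ permanents of the coefficient matrix. So the case $a_i=b_j=1$ reads as follows.

\begin{corollary}\label{c:per}
Let $A$ be an $n\times m$ matrix over a field of characteristic zero. Suppose that, for every $s$, any $s$ rows have nonzero entries in at least $2s-1$ columns. Then $A$ has an $n\times n$ submatrix with nonzero permanent.
\end{corollary}

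Any $s$ rows of an invertible matrix have nonzero entries in at least $s$ columns. Hence the corollary applies to $(M\ M')$ for any two invertible matrices, and Kahn's conjecture holds in characteristic zero.

To see that $2s-1$ cannot be lowered, take the $n-1$ forms $x_{2i-1}-x_{2i}$ and the form $x_1+\dots+x_{2n-2}$. Their product contains no square-free monomial. The hypothesis fails only for the set of all $n$ rows, and only by one column.

Theorem \ref{t:main} also shows that if any $s$ of the forms involve at least $s/\delta$ variables, then $\ell_1\cdots\ell_n$ contains a monomial with all exponents at most $\lceil2\delta\rceil$. In characteristic zero this confirms the conjecture of Anholcer et al.\ \cite{An} on the Alon--Tarsi number of hypergraph polynomials.

\subsection{Sums at the vertices of a graph}

Karo\'nski, \L uczak and Thomason \cite{KLT} conjectured that the edges of a simple graph without isolated edges can be weighted by $1,2,3$ so that adjacent vertices receive different sums. Keusch \cite{Ke} proved this. Bartnicki, Grytczuk and Niwczyk \cite{BGN} conjectured that the same holds when each edge has its own list of three real weights. Wong and Zhu \cite{WZ} conjectured that one may also prescribe weights on the vertices. Cao \cite{Cao} showed that lists of size $17$ suffice, and Zhu \cite{Zhu} that lists of size $5$ do. We prove both conjectures.

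\begin{theorem}\label{t:123}
Let $H$ be a finite simple graph without isolated edges and let $K$ have characteristic zero. Give each vertex $v$ a weight $w_v\in K$ and each edge $e$ a list $X_e\subset K$ of three elements. Then one can choose $x_e\in X_e$ so that the sums $w_v+\sum_{e\ni v}x_e$ are different at the two ends of every edge.
\end{theorem}

The triangle shows that two elements are not enough.

\subsection{Complete sequences}

Call $A$ \emph{complete} if $S_A=\BZ_p^n$. Jaeger, Linial, Payan and Tarsi \cite{JLPT} conjectured that the union, with repetitions, of $c(p)$ linear bases is always complete. Alon, Linial and Meshulam \cite{ALM} proved this with $O(p\log n)$ bases. They also made a conjecture on permanents which would give $c(p)=p$. Nagy, Pach and Tomon \cite{NPT} proved a weak form of the first conjecture, Yu \cite{Yu3} showed that four bases suffice for $p=3$, and Jafari \cite{Ja} obtained the bound $p$ for the spanning trees of a graph.

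The next theorem is the source of all our results.

\begin{theorem}\label{t:modp}
For every $r$ there is a number $p_0(r)$ with the following property. Let $\ell_1,\dots,\ell_r$ be linear forms in $x_1,\dots,x_d$ over a field of characteristic $p\ge p_0(r)$. Let $b_1,\dots,b_r\ge0$ be integers such that
\begin{equation}\label{e:rank}
\sum_{j\in J}(b_j+1)\le p\cdot\rk(J)\qquad\text{for all }J\subset[r].
\end{equation}
Then $\ell_1^{b_1}\cdots\ell_r^{b_r}$ does not belong to the ideal $(x_1^p,\dots,x_d^p)$.
\end{theorem}

\begin{theorem}\label{t:ALM}
Let $A$ be the union of $p$ bases of $K^n$, where $K$ has characteristic $p$. Suppose that $A$ has at most $m$ distinct vectors and that $p$ is sufficiently large in terms of $m$. Then the matrix obtained from $A$ by taking every row $p-1$ times has a square submatrix of order $(p-1)n$ with nonzero permanent. If $K=\BZ_p$, then $A$ is complete.
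\end{theorem}

For odd $p$, one cannot use $p-1$ bases: $p-2$ copies of $\{(1,0),(0,1)\}$ and one copy of $\{(1,1),(1,-1)\}$ do not represent $(0,-1)$. Theorem \ref{t:ALM} is only a partial answer to Question \ref{q2}. It is the permanent conjecture of \cite{ALM} under a restriction on $p$ which we have not been able to remove. For the same reason we do not obtain Kahn's conjecture in small characteristic.

\medskip

{\it Origins of the method.} We regard the coefficient of $(x_1\cdots x_d)^{p-1}$ as an integral in characteristic $p$, as Schechtman and Varchenko do in \cite{SV}. We show that it is nonzero using the theorem of Deligne and Illusie \cite{DI}. This follows the way Hara \cite{Ha} and Mehta and Srinivas \cite{MS} proved that rational singularities become $F$-rational modulo large primes. Their arguments use Serre vanishing, which needs a margin of ampleness. Here the sheaves in question have no twist at all, and their cohomology vanishes by Brieskorn's theorem, as in the work of Esnault, Schechtman and Viehweg \cite{ESV}. This is why the loss in \eqref{e:rank} is exactly one unit for each form. For two variables, estimates of this kind were obtained by Monsky \cite{Mo} from Mason's theorem.

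\section{Main lemmas}

We use two standard combinatorial results, due to Alon \cite{Al} and Edmonds \cite{Ed}.

\begin{lemma}\label{l:CN}
Let $f\in K[x_1,\dots,x_m]$ contain a monomial $x_1^{\alpha_1}\cdots x_m^{\alpha_m}$ of degree $\deg f$. If $X_i\subset K$ and $|X_i|>\alpha_i$ for all $i$, then $f$ is nonzero at some point of $X_1\times\dots\times X_m$.
\end{lemma}

\begin{lemma}\label{l:Ed}
If every subfamily $T$ of a finite family of vectors satisfies $|T|\le p\cdot\rk(T)$, then the family can be partitioned into $p$ independent families.
\end{lemma}

The other tools are geometric. Let $\ell_1,\dots,\ell_r$ be nonzero linear forms in $d\ge2$ variables over $K$. Put $N=d-1$, and let $U\subset\BP^N$ be the complement of the hyperplanes $\ell_j=0$. A \emph{model} of these forms consists of a smooth projective variety $X$, a simple normal crossing divisor $D$ on $X$, and a morphism $\pi:X\to\BP^N$ such that $\pi^{-1}(U)=X\setminus D$ and $\pi$ is an isomorphism over $U$. In characteristic zero a model exists by Hironaka's theorem \cite{Hi}.

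Given a model, we write
$$\Omega^i=\Omega_X^i(\log D)$$
for the locally free sheaf of $i$-forms with logarithmic poles along $D$. If $\Gamma$ is a divisor supported on $D$, then $\Omega^i(\Gamma)$ is a sheaf of rational forms, and these sheaves form a complex $\Omega^\bullet(\Gamma)$ under exterior differentiation. If $h$ is an invertible function on $U$, then $dh/h$ is a global section of $\Omega^1$.

\begin{lemma}\label{l:Br}
In characteristic zero, every model satisfies
\begin{equation}\label{e:van}
H^q(X,\Omega^i)=0\qquad\text{for all }q>0\text{ and all }i.
\end{equation}
\end{lemma}

\begin{proof}
This observation is from \cite{ESV}. We may take $K=\mathbf C$. By Deligne \cite[Corollaire 3.2.13]{De},
$$\dim H^k(U,\mathbf C)=\sum_{q+i=k}\dim H^q(X,\Omega^i).$$
By Brieskorn \cite{Br}, $H^k(U,\mathbf C)$ is spanned by the classes of $k$-fold products of the forms $d\log(\ell_j/\ell_1)$. These products lie in $H^0(X,\Omega^k)$. So the term with $q=0$ accounts for the whole sum.
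\end{proof}

For a perfect field $K$ of characteristic $p$, let $W_2(K)$ be its ring of Witt vectors of length two. The pair $(X,D)$ \emph{lifts} if it is the reduction of a smooth scheme over $W_2(K)$ with a relative simple normal crossing divisor. Let $\Fr:X\to X$ be the absolute Frobenius map. The following is the logarithmic form of the theorem of Deligne and Illusie \cite[4.2.3]{DI}; see also \cite[\S10]{EV}.

\begin{theorem}\label{t:DI}
Let $K$ be perfect of characteristic $p>N$, and suppose that $(X,D)$ lifts. Then, in the derived category of $\CO_X$-modules,
$$\Fr_*\Omega^\bullet\ \cong\ \bigoplus_{i=0}^N\Omega^i[-i].$$
\end{theorem}

In large characteristic we can use both results at once.

\begin{lemma}\label{l:model}
Fix $r$ and $d\ge2$. Over a perfect field $K$ of sufficiently large characteristic, any $r$ nonzero linear forms in $d$ variables have a model which lifts and satisfies \eqref{e:van}.
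\end{lemma}

\begin{proof}
Such families of forms are the points of the scheme $Y=(\mathbf A^d\setminus\{0\})^r$ over $\BZ$. Let $Z$ be an integral closed subscheme of $Y$ whose function field has characteristic zero. The forms given by the generic point of $Z$ have a model, and it satisfies \eqref{e:van} by Lemma \ref{l:Br}.

This model extends to a family of models over a dense open set $Z^\circ\subset Z$. That is, it extends to a smooth projective $Z^\circ$-scheme with a relative simple normal crossing divisor and a morphism to $\BP^N_{Z^\circ}$, such that every fibre is a model of the corresponding forms. Shrink $Z^\circ$ so that it is smooth over $\BZ$ and, by semicontinuity, so that every fibre satisfies \eqref{e:van}. By smoothness, every $K$-point of $Z^\circ$ extends to a $W_2(K)$-point. Pulling back the family to this point lifts the fibre. So the conclusion holds at all $K$-points of $Z^\circ$.

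Start with $Z=Y$ and repeat with the irreducible components of $Z\setminus Z^\circ$. By Noetherian induction, $Y$ is covered by finitely many sets $Z^\circ$ and finitely many closed sets, each of which lies over a single prime. It remains to take the characteristic larger than these primes.
\end{proof}

\section{Proof of Theorem \ref{t:modp}}

Put $f=\ell_1^{b_1}\cdots\ell_r^{b_r}$ and $I=(x_1^p,\dots,x_d^p)$. Whether $f$ lies in $I$ is unaffected by extending the field, so we assume that the field is perfect. The ideal $I$ is generated by the $p$-th powers of all linear forms, so it does not depend on the coordinates. After changing coordinates and discarding unused variables, we may assume that $\rk([r])=d\le r$. By \eqref{e:rank}, no $\ell_j$ is zero.

If $d=1$, then \eqref{e:rank} gives $\deg f<p$, and we are done. Let $d\ge2$. Choose $p_0(r)>r$ so that Lemma \ref{l:model} applies for all $2\le d\le r$, and fix a model $(X,D,\pi)$ given by that lemma.

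Consider the family containing $b_j+1$ copies of each $\ell_j$. By \eqref{e:rank} and Lemma \ref{l:Ed}, it splits into $p$ independent families. Extend each of them to a basis, using forms from the list $\ell_1,\dots,\ell_r$. Let $P_k$ be the product of the $d$ forms in the $k$-th basis, and set
$$P=P_1\cdots P_p,\qquad \varphi_k=\frac{P_k}{\ell_1^{d}},\qquad \varphi=\varphi_1\cdots\varphi_p=\frac{P}{\ell_1^{pd}}.$$
Then $P$ is divisible by $\prod_j\ell_j^{b_j+1}$. The functions $\varphi_k$ and $\varphi$ are invertible on $U$, so their divisors on $X$ are supported on $D$. Define
$$\Gamma=-\sum_E\Big\lceil\frac{\ord_E\varphi}{p}\Big\rceil E,$$
where $E$ runs over the components of $D$. Notice that $p\Gamma\le-\dv\varphi$. Finally, let
$$\theta=\sum_{i=1}^d(-1)^{i-1}x_i\,dx_1\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_d .$$

\begin{lemma}\label{l:section}
$H^0(X,\Omega^N(\Gamma))\neq0$.
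\end{lemma}

\begin{proof}
The rational $N$-form $\eta=\theta/\ell_1^d$ is nonzero and is regular on $U$. If $z_1,\dots,z_d$ is the $k$-th basis, then $\eta/\varphi_k=\theta/(z_1\cdots z_d)$ is a constant multiple of
$$d\log(z_2/z_1)\wedge\dots\wedge d\log(z_d/z_1).$$
This is a section of $\Omega^N$, so it has at most a simple pole along each component $E$ of $D$. Thus
$$\ord_E\eta+1\ge\ord_E\varphi_k\qquad(k=1,\dots,p).$$
Averaging over $k$ gives $\ord_E\eta+1\ge(\ord_E\varphi)/p$. The left side is an integer, so we may round the right side up. This says that $\eta$ is a section of $\Omega^N(\Gamma)$.
\end{proof}

Call a rational $N$-form \emph{exact} if it is the differential of a rational $(N-1)$-form.

\begin{lemma}\label{l:exact}
There is $\omega\in H^0(X,\Omega^N)$ such that $\varphi\omega$ is not exact.
\end{lemma}

\begin{proof}
Since $p\Gamma\le-\dv\varphi$, we have an inclusion of complexes
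$$\mathcal K=\Omega^\bullet(p\Gamma)\ \subset\ \mathcal L=\Omega^\bullet(-\dv\varphi)=\varphi\,\Omega^\bullet .$$
At the generic point of $X$, both become the complex of rational forms. Let $R$ be its top cohomology, the space of rational $N$-forms modulo exact ones. The inclusion and the restriction to the generic point give maps on hypercohomology
\begin{equation}\label{e:maps}
\BH^N(X,\mathcal K)\longrightarrow\BH^N(X,\mathcal L)\longrightarrow R .
\end{equation}

We first show that the composite is not zero. Exterior differentiation commutes with multiplication by $p$-th powers. Hence $\Fr_*\mathcal K=(\Fr_*\Omega^\bullet)\otimes\CO_X(\Gamma)$ as complexes, and Theorem \ref{t:DI} gives
$$\Fr_*\mathcal K\cong\bigoplus_{i=0}^N\Omega^i(\Gamma)[-i].$$
The map $\Fr$ is the identity on the underlying space, so $\Fr_*$ changes neither hypercohomology nor stalks. The decomposition therefore exhibits $H^0(X,\Omega^N(\Gamma))$ as a summand of $\BH^N(X,\mathcal K)$, and it identifies $R$ with the generic stalk of $\Omega^N(\Gamma)$. On this summand the composite \eqref{e:maps} is the restriction of a section to the generic point, which is injective. The summand is nonzero by Lemma \ref{l:section}.

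It follows that the second map in \eqref{e:maps} is not zero. Each term $\varphi\,\Omega^i$ of $\mathcal L$ is isomorphic to $\Omega^i$ as a sheaf, so it has no higher cohomology by \eqref{e:van}. Thus $\BH^N(X,\mathcal L)$ is computed by the complex of global sections. In particular, every class in it is represented by a form $\varphi\omega$ with $\omega\in H^0(X,\Omega^N)$. One of these forms has nonzero image in $R$.
\end{proof}

Now we return to $\BP^N$. Let $Q$ be the product of a maximal family of pairwise non-proportional forms among the $\ell_j$. The proper birational map $\pi$ is an isomorphism outside a subset of $\BP^N$ of codimension at least two. So the form $\omega$ of Lemma \ref{l:exact} is regular on $U$ and has at most a simple pole along each hyperplane $\ell_j=0$. Therefore
$$\omega=\frac{g\,\theta}{Q}$$
for a homogeneous polynomial $g$ of degree $\deg Q-d$.

Put $G=gP/Q$. This is a homogeneous polynomial of degree $d(p-1)$. It is a multiple of $f$, because $\prod_j\ell_j^{b_j+1}$ divides $P$ and $Q$ divides $\prod_j\ell_j$. In the coordinates $y_i=x_i/x_d$, $i\le N$, we have
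\begin{equation}\label{e:chart}
\varphi\omega=\pm\,(x_d/\ell_1)^{pd}\;G(y_1,\dots,y_N,1)\,dy_1\wedge\dots\wedge dy_N .
\end{equation}

Suppose that $f\in I$. Then $G\in I$, so $G$ does not contain $(x_1\cdots x_d)^{p-1}$. Let $x^\alpha$ be a monomial contained in $G$. The $d$ positive integers $\alpha_i+1$ have sum $pd$ and are not all equal to $p$. Hence at least two of them are not divisible by $p$, and we can choose $i\le N$ with $p\nmid\alpha_i+1$. The form $y_1^{\alpha_1}\cdots y_N^{\alpha_N}\,dy_1\wedge\dots\wedge dy_N$ is then exact, as we see by integrating in $y_i$.

The first factor in \eqref{e:chart} is a $p$-th power, so it commutes with differentiation. Thus $\varphi\omega$ is exact, contrary to Lemma \ref{l:exact}. We conclude that $f\notin I$. \qed

\section{Proof of Theorem \ref{t:main}}

Call a monomial $x^\alpha$ \emph{admissible} if $\alpha_i\le a_i$ for all $i$. A polynomial contains an admissible monomial exactly when it is nonzero in the algebra
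$$K[x_1,\dots,x_m]/(x_1^{a_1+1},\dots,x_m^{a_m+1}).$$
Define the \emph{excess} of $J\subset[n]$ by
$$\varepsilon(J)=\sum_{j\in J}(b_j+1)-\sum_{i\in V(J)}a_i ,$$
and put $f_J=\prod_{j\in J}\ell_j^{b_j}$. Condition \eqref{e:hall} says that $\varepsilon(J)\le1$ for all $J$. We begin with a slightly weaker statement.

\begin{lemma}\label{l:weak}
If $\varepsilon(J)\le0$ for all $J$, then $f_{[n]}$ contains an admissible monomial.
\end{lemma}

\begin{proof}
The nonzero coefficients of the forms, together with their inverses, generate a finitely generated subring of $K$. This ring has residue fields of arbitrarily large characteristic. Choose one whose characteristic $p$ exceeds $p_0(n+m)$, $\sum_j(b_j+1)$ and all the $a_i$. Reduction to this field does not change the sets $V(J)$, and a coefficient whose reduction is nonzero is itself nonzero. So it suffices to prove the lemma over the residue field.

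We apply Theorem \ref{t:modp} to the forms $\ell_j$ with exponents $b_j$ and the forms $x_i$ with exponents $p-1-a_i$. Consider the subfamily consisting of the $\ell_j$ with $j\in J$ and the $x_i$ with $i\in T$. For it, the left side of \eqref{e:rank} is
$$p|T|-\sum_{i\in T}a_i+\sum_{j\in J}(b_j+1).$$
If $V(J)\subset T$, then the subfamily has rank $|T|$, and this expression is at most $p|T|+\varepsilon(J)\le p|T|$. Otherwise the rank is at least $|T|+1$, and the expression is at most $p|T|+p$ by the choice of $p$. So \eqref{e:rank} holds.

It follows that $f_{[n]}\prod_ix_i^{p-1-a_i}$ contains a monomial with all exponents at most $p-1$. Dividing by $\prod_ix_i^{p-1-a_i}$, we obtain an admissible monomial of $f_{[n]}$.
\end{proof}

We may now assume that some set has excess $1$. Let $J$ be such a set which is minimal under inclusion. Then $J$ is nonempty, and its proper subsets have excess at most $0$. We gain the last unit by gluing two copies of $J$, in the manner of Haj\'os's construction of critical graphs.

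\begin{lemma}\label{l:glue}
$f_J$ contains an admissible monomial.
\end{lemma}

\begin{proof}
Suppose that it does not. Fix $j\in J$ and write $f_J=\ell_j^{b_j}h$. Take a second copy $x_i'$ of the variables, with the same bounds $a_i$, and let $\ell_j'$ and $h'$ be the copies of $\ell_j$ and $h$. Consider
$$(\ell_j+\ell_j')^{2b_j-1}\,h\,h'.$$
Each term in the binomial expansion is a multiple of $\ell_j^{b_j}h$ or of $(\ell_j')^{b_j}h'$. So this product contains no admissible monomial.

On the other hand, a subfamily of its linear factors corresponds to two sets $J_1,J_2\subset J$ which either both contain $j$ or both omit $j$. In the first case its excess is $\varepsilon(J_1)+\varepsilon(J_2)-2\le0$, since the form $\ell_j+\ell_j'$ contributes $2b_j$ in place of $2(b_j+1)$. In the second case $J_1$ and $J_2$ are proper subsets of $J$, and the excess is $\varepsilon(J_1)+\varepsilon(J_2)\le0$. This contradicts Lemma \ref{l:weak}.
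\end{proof}

For $j\notin J$, let $\bar\ell_j$ be obtained from $\ell_j$ by setting the variables indexed by $V(J)$ equal to zero. For these forms, a set $J'\subset[n]\setminus J$ has excess
$$\varepsilon(J\cup J')-\varepsilon(J)\le0 .$$
By Lemma \ref{l:weak}, the product $\bar f=\prod_{j\notin J}\bar\ell_j^{\,b_j}$ contains an admissible monomial. The polynomials $f_J$ and $\bar f$ involve disjoint sets of variables, so $f_J\bar f$ contains one as well.

Finally, $f_J\bar f$ is the part of $f_{[n]}$ of lowest degree in the variables indexed by $V(J)$. Every monomial it contains is therefore contained in $f_{[n]}$. \qed

\section{Proofs of Theorems \ref{t:cover} and \ref{t:ALM}}

\begin{proof}[Proof of Theorem \ref{t:cover}]
Let the hyperplanes be $\ell_j=c_j$, $j\in[n]$. Put $a_i=|X_i|-1$ and $b_j=1$, so that $\varepsilon(J)=2|J|-\sum_{i\in V(J)}a_i$. Every variable occurs, so the assertion is that $\varepsilon([n])\ge2$. Suppose that $\varepsilon([n])\le1$.

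Choose a proper subset $J$ of $[n]$ with the largest excess. The empty set is allowed, so $\varepsilon(J)\ge0$. Since the cover is essential, some point of the grid lies on none of the hyperplanes indexed by $J$. Fix the variables indexed by $V(J)$ to be the coordinates of this point. The hyperplanes indexed by $J$ are then avoided, whatever values the other variables take.

The remaining equations become $\bar\ell_j=\bar c_j$, $j\notin J$, where $\bar\ell_j$ is a linear form in the other variables. For these forms, a set $J'\subset[n]\setminus J$ has excess $\varepsilon(J\cup J')-\varepsilon(J)$. This is at most $0$ if $J\cup J'\ne[n]$, and at most $1$ otherwise. By Theorem \ref{t:main}, $\prod_{j\notin J}\bar\ell_j$ contains an admissible monomial.

This product is the top degree part of $\prod_{j\notin J}(\bar\ell_j-\bar c_j)$. Lemma \ref{l:CN} now gives a point of the grid which lies on none of the $n$ hyperplanes, a contradiction.
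\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ALM}]
We may assume that $A$ has exactly $m$ distinct vectors $v_1,\dots,v_m$. Let $\mu_i\le p$ be the multiplicity of $v_i$. Let $u_1,\dots,u_n$ be the coordinates of $\sum_ix_iv_i$. These are independent linear forms, and $n\le m$.

We apply Theorem \ref{t:modp} to the forms $u_k$ with exponent $p-1$ and, for each $i$ with $\mu_i<p$, the form $x_i$ with exponent $p-1-\mu_i$. There are at most $2m$ forms. Consider the subfamily consisting of the $u_k$ with $k\in J$ and the $x_i$ with $i\in T$. Its rank is $|J|+|T|-w$, where $w$ is the dimension of the space of linear combinations of these $u_k$ which involve only variables indexed by $T$. So \eqref{e:rank} amounts to
$$\sum_{i\in T}\mu_i\ge pw .$$
The combinations in question give $w$ independent functionals on $K^n$ which vanish on every $v_i$ with $i\notin T$. Each of the $p$ bases therefore has at least $w$ vectors indexed by $T$, and the inequality follows.

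We conclude that $(u_1\cdots u_n)^{p-1}$ contains a monomial $x^\alpha$ with $\alpha_i\le\min(\mu_i,p-1)$ for all $i$. Its coefficient, multiplied by the unit $\prod_i\alpha_i!$, is the permanent of the matrix in which $v_i$ is used $\alpha_i$ times and every row is taken $p-1$ times. This proves the first assertion.

If $K=\BZ_p$ and $c\in\BZ_p^n$, apply Lemma \ref{l:CN} to
$$\prod_{k=1}^n\big(1-(u_k-c_k)^{p-1}\big)$$
with $X_i=\{0,1,\dots,\alpha_i\}$. We obtain integers $0\le x_i\le\mu_i$ with $\sum_ix_iv_i=c$.
\end{proof}

\section{Proof of Theorem \ref{t:123}}

We may assume that $H$ is connected and has at least two edges. For an edge $e=uv$, put
$$\ell_e=\sum_{e'\ni u}x_{e'}-\sum_{e'\ni v}x_{e'} .$$
We need a point of $\prod_eX_e$ at which $\prod_{e=uv}(\ell_e+w_u-w_v)$ is nonzero. By Lemma \ref{l:CN}, it suffices to show that $\prod_e\ell_e$ contains a monomial with all exponents at most $2$.

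The variables in $\ell_e$ are those of the edges adjacent to $e$. So, for a set $J$ of edges, $V(J)$ is the set of edges adjacent to some edge of $J$.

\begin{lemma}\label{l:line}
$|V(J)|\ge|J|$, unless $H$ is a tree and $J$ contains a perfect matching of $H$.
\end{lemma}

\begin{proof}
Let $M$ consist of the edges of $J$ which are adjacent to no other edge of $J$. Then $M$ is a matching, $V(M)$ is disjoint from $J$, and $V(J)$ contains both $J\setminus M$ and $V(M)$. So $|V(J)|<|J|$ implies $|V(M)|<|M|$.

Form a multigraph with vertex set $M$ and edge set $V(M)$. An edge of $V(M)$ joins the two members of $M$ which it meets, or is a loop if it meets only one. If $|V(M)|<|M|$, then some component of this multigraph is a tree, with vertex set $M'$ say.

Every edge of $H$ which meets an edge of $M'$ then has both ends covered by $M'$. As $H$ is connected, $M'$ is a perfect matching of $H$. Moreover $H$ has $2|M'|$ vertices and $|M'|+(|M'|-1)$ edges, so it is a tree.
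\end{proof}

We distinguish two cases.

\medskip

{\bf Case 1.} {\it $H$ is not a tree with a perfect matching.} By Lemma \ref{l:line}, we have $2|J|\le2|V(J)|$ for all $J$. So Theorem \ref{t:main} applies with every $b_e=1$ and every $a_e=2$.

\medskip

{\bf Case 2.} {\it $H$ is a tree with a perfect matching.} Let $u,v,w$ be the first three vertices of a longest path. Any further neighbour of $v$ would be a leaf, and two leaves at $v$ would exclude a perfect matching. So $v$ has degree two, and $\ell_{uv}=\pm x_{vw}$.

Apply Theorem \ref{t:main} to the forms $\ell_e$ with $e\ne uv$. Take every $b_e=1$, take $a_{vw}=1$, and take $a_e=2$ for all other edges. The edge $uv$ belongs to every perfect matching. So Lemma \ref{l:line} gives $|V(J)|\ge|J|$ whenever $uv\notin J$, and then
$$1+\sum_{e\in V(J)}a_e\ge2|V(J)|\ge2|J| .$$
Thus $\prod_{e\ne uv}\ell_e$ contains an admissible monomial. Multiplying it by $x_{vw}$ gives a monomial of $\prod_e\ell_e$ with all exponents at most $2$. \qed

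\begin{thebibliography}{99}

\bibitem{Al} N. Alon, Combinatorial Nullstellensatz, Combin. Probab. Comput. 8 (1999), 7--29.

\bibitem{ALM} N. Alon, N. Linial and R. Meshulam, Additive bases of vector spaces over prime fields, J. Combin. Theory Ser. A 57 (1991), 203--210.

\bibitem{An} M. Anholcer, B. Bosek, G. Gutowski, M. Laso\'n, J. Przyby\l o, O. Serra, M. Tuczy\'nski, L. Vena and M. Zaj\k{a}c, Alon--Tarsi for hypergraphs, preprint.

\bibitem{ABM} I. Araujo, J. Balogh and L. Mattos, New lower bounds for essential covers of the cube, Israel J. Math.

\bibitem{BGN} T. Bartnicki, J. Grytczuk and S. Niwczyk, Weight choosability of graphs, J. Graph Theory 60 (2009), 242--256.

\bibitem{Br} E. Brieskorn, Sur les groupes de tresses, S\'eminaire Bourbaki 1971/72, Lecture Notes in Math. 317, Springer, 1973, 21--44.

\bibitem{Cao} L. Cao, Total weight choosability of graphs: towards the 1-2-3-conjecture, J. Combin. Theory Ser. B 149 (2021), 109--146.

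\bibitem{De} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{DI} P. Deligne and L. Illusie, Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham, Invent. Math. 89 (1987), 247--270.

\bibitem{Ed} J. Edmonds, Minimum partition of a matroid into independent subsets, J. Res. Nat. Bur. Standards 69B (1965), 67--72.

\bibitem{ESV} H. Esnault, V. Schechtman and E. Viehweg, Cohomology of local systems on the complement of hyperplanes, Invent. Math. 109 (1992), 557--561.

\bibitem{EV} H. Esnault and E. Viehweg, Lectures on Vanishing Theorems, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem{Ha} N. Hara, A characterization of rational singularities in terms of injectivity of Frobenius maps, Amer. J. Math. 120 (1998), 981--996.

\bibitem{Hi} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero, Ann. of Math. 79 (1964), 109--326.

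\bibitem{JLPT} F. Jaeger, N. Linial, C. Payan and M. Tarsi, Group connectivity of graphs---a nonhomogeneous analogue of nowhere-zero flow properties, J. Combin. Theory Ser. B 56 (1992), 165--182.

\bibitem{Ja} A. Jafari, The modular Nash--Williams theorem, arXiv:2610.07034.

\bibitem{KLT} M. Karo\'nski, T. \L uczak and A. Thomason, Edge weights and vertex colours, J. Combin. Theory Ser. B 91 (2004), 151--157.

\bibitem{Ke} R. Keusch, A solution to the 1-2-3 conjecture, J. Combin. Theory Ser. B 166 (2024), 183--202.

\bibitem{LR} N. Linial and J. Radhakrishnan, Essential covers of the cube by hyperplanes, J. Combin. Theory Ser. A 109 (2005), 331--338.

\bibitem{MS} V. B. Mehta and V. Srinivas, A characterization of rational singularities, Asian J. Math. 1 (1997), 249--271.

\bibitem{Mo} P. Monsky, Mason's theorem and syzygy gaps, J. Algebra 303 (2006), 373--381.

\bibitem{NPT} J. Nagy, P. P. Pach and I. Tomon, Additive bases, coset covers, and non-vanishing linear maps, arXiv:2111.13658.

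\bibitem{NSV} H. H. Nguyen, E. Szemer\'edi and V. H. Vu, Subset sums in $\BZ_p$, arXiv preprint, 2006.

\bibitem{SX} L. Sauermann and Z. Xu, Essential covers of the hypercube require many hyperplanes, Combin. Probab. Comput. (2025).

\bibitem{SV} V. Schechtman and A. Varchenko, Solutions of KZ differential equations modulo $p$, Ramanujan J. 48 (2019), 655--683.

\bibitem{WZ} T.-L. Wong and X. Zhu, Total weight choosability of graphs, J. Graph Theory 66 (2011), 198--212.

\bibitem{YY} G. Yehuda and A. Yehudayoff, A lower bound for essential covers of the cube, Combinatorica 44 (2024).

\bibitem{Yu1} Y. Yu, The permanent rank of a matrix, J. Combin. Theory Ser. A 85 (1999), 237--242.

\bibitem{Yu3} Y. Yu, The permanent rank of a matrix (part three): note on the additive basis conjecture, arXiv:2510.01300.

\bibitem{Zhu} X. Zhu, Every nice graph is $(1,5)$-choosable, J. Combin. Theory Ser. B 157 (2022), 524--551.

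\end{thebibliography}

\end{document}
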